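\documentclass[leqno,11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CM}{\mathcal{C}_M}
\newcommand{\CN}{\mathcal{C}_N}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\brac}[1]{\left(#1\right)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

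\title{Sums of two squares in Gevrey and Denjoy--Carleman classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every nonnegative Gevrey function on the real line is a sum of two squares of Gevrey functions of the same order. We then determine the exact loss of regularity in any non-quasianalytic, derivation-closed Denjoy--Carleman class: the weight sequence $M_k$ has to be replaced by $\sqrt{M_{2k}}$. Thus the class is preserved if and only if it has moderate growth. The proof splits the zeros of an almost holomorphic extension at random, and rests on an inequality whose constant does not depend on the number of zeros. Finally, we show that a stationary Gaussian sequence with stretched exponential covariance is a moving average whose coefficients decay with the same stretching exponent.
\end{abstract}

\section{Introduction}

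A \emph{weight sequence} is a logarithmically convex sequence $M=(M_k)_{k\ge0}$ with $1=M_0\le M_1$. Given an open interval $I\subset\R$, the Denjoy--Carleman class $\CM(I)$ consists of the smooth functions $f:I\to\C$ such that every compact $K\subset I$ admits a constant $A$ with
\begin{equation*}
\sup_{x\in K}|f^{(k)}(x)|\le A^{k+1}\,k!\,M_k\quad\text{for all }k\ge0.
\end{equation*}
The choice $M_k=k!^{s-1}$ with $s>1$ gives the Gevrey class $G^s(I)$. We say that $M$ is \emph{non-quasianalytic} if $\sum_{k\ge1}M_{k-1}/(kM_k)<\infty$, that it is \emph{derivation-closed} if $M_{k+1}\le A^{k+1}M_k$ for some $A$, and that it has \emph{moderate growth} if $M_{j+k}\le A^{j+k}M_jM_k$ for some $A$. Gevrey sequences have all three properties.

This paper concerns the denominator-free form of Hilbert's seventeenth problem in these classes. G.~Glaeser \cite{G63} showed that the square root of a nonnegative smooth function need not be $C^2$, even when the function is flat at its only zero. Allowing the root to change sign does not repair this \cite{BBCP06}. Sums of squares behave better. C.~Fefferman and D.~H.~Phong \cite{FP78} proved that nonnegative $C^{3,1}$ functions are sums of squares of $C^{1,1}$ functions in every dimension. The closest result to ours is due to J.-M.~Bony \cite{B05}: for each finite $m$, a nonnegative $C^{2m}$ function on an interval is a sum of two squares of $C^m$ functions. The two functions depend on $m$, so the theorem does not bound all derivatives of a single decomposition. This leaves the following problem.

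\begin{problem}\label{prob:class}
Let $M$ be a weight sequence.
\begin{enumerate}[(A)]
\item Is every nonnegative $f\in\CM(\R)$ a finite sum of squares of real functions in $\CM(\R)$?
\item If not, what is the smallest class in which the squares can always be found?
\end{enumerate}
\end{problem}

In a quasianalytic, derivation-closed class, the zeros of a nonzero $f\ge0$ have finite even order, and one square suffices. The difficulty lies in the non-quasianalytic classes, where zeros and small local minima can accumulate. To our knowledge, Problem \ref{prob:class} has been open for all of these classes, including the Gevrey classes. For the latter the answer to (A) is yes.

\begin{theorem}\label{thm:gevrey}
Let $s>1$. For every nonnegative $f\in G^s(\R)$ there are real $g_1,g_2\in G^s(\R)$ with $f=g_1^2+g_2^2$.
\end{theorem}

No assumption is made on the zeros or the local minima of $f$. Theorem \ref{thm:gevrey} is a special case of our solution to Problem \ref{prob:class}.

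\begin{theorem}\label{thm:class}
Let $M$ be a non-quasianalytic, derivation-closed weight sequence, and let $N$ be any weight sequence. The following are equivalent.
\begin{enumerate}[(A)]
\item Every nonnegative $f\in\CM(\R)$ is a sum of two squares of real functions in $\CN(\R)$.
\item Every nonnegative $f\in\CM(\R)$ is a finite sum of squares of real functions in $\CN(\R)$.
\item $\sup_{k\ge1}\brac{M_{2k}/N_k^2}^{1/k}<\infty$.
\end{enumerate}
In particular, these statements hold with $N=M$ if and only if $M$ has moderate growth.
\end{theorem}

For example, when $M_k=e^{k^2}$ the optimal class is given by $N_k=e^{2k^2}$. Two squares cannot be replaced by one, and the line cannot be replaced by the plane; see Remark \ref{rem:limits}.

Writing $u=g_1+ig_2$, we are looking for a complex function with $|u|^2=f$. Theorem \ref{thm:class} depends on a quantitative question about such functions.

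\begin{problem}\label{prob:bounds}
Given bounds for all derivatives of $f\ge0$, how small can the derivatives of a single solution of $|u|^2=f$ be made?
\end{problem}

\begin{theorem}\label{thm:bounds}
There is an absolute constant $C$ with the following property. Let $M$ be any weight sequence, and let $f\in C^\infty((-3,3))$ be nonnegative with $|f^{(k)}|\le k!\,M_k$ for all $k\ge0$. Then there is a smooth $u:[-1,1]\to\C$ such that $|u|^2=f$ on $[-1,1]$ and
\begin{equation}\label{eq:bounds}
|u^{(k)}|\le C^{k+1}\,k!\,\sqrt{M_{2k+5}}\quad\text{for all }k\ge0.
\end{equation}
\end{theorem}

For each $M$ and $k$ there is an admissible $f$ for which every solution satisfies $|u^{(k)}(0)|\ge e^{-k}k!\sqrt{M_{2k}}$; see Lemma \ref{lem:block}. So \eqref{eq:bounds} is optimal apart from the value of $C$ and the shift of the index by $5$.

To prove Theorem \ref{thm:bounds}, we extend $f$ to a function $F$ of a complex variable whose $\db$-derivative is very small near the real axis. The function $\sqrt F$ branches at the nonreal zeros of $F$. To remove the branching, we multiply $F$ by a rational function that has modulus one on $\R$ and has a zero or a pole at each zero of $F$. There is no a priori bound on the number of zeros, so the choice between zeros and poles has to be balanced.

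Let $Z=\{a_1,\dots,a_n\}$ be a set of distinct points of the upper half-plane $\HH$. For $\eps\in\{\pm1\}^n$, put
\begin{equation}\label{eq:weights}
B_\eps(z):=\prod_{j=1}^n\brac{\frac{z-a_j}{z-\bar a_j}}^{\eps_j}
\quad\text{and}\quad
\PP(\eps):=c_Z\prod_{i<j}\abs{\frac{a_i-a_j}{a_i-\bar a_j}}^{\eps_i\eps_j/2},
\end{equation}
where $c_Z$ makes $\PP$ a probability measure. We write $\E$ for the corresponding expectation.

\begin{theorem}\label{thm:split}
For every finite $Z\subset\HH$ and every $z\in\HH\setminus Z$,
\begin{equation*}
\E\,|B_\eps(z)|\le\frac{2\im z}{\dist(z,Z\cup\R)}.
\end{equation*}
\end{theorem}

The weights in \eqref{eq:weights} are not new. They are the terms in the formula for the squared spin correlations of the critical Ising model in a half-plane, due to T.~Burkhardt and I.~Guim \cite{BG93} and proved by D.~Chelkak, C.~Hongler, and K.~Izyurov \cite{CHI15}. The residue identity \eqref{eq:mass} in our proof is modeled on the uniqueness argument for holomorphic spinors in \cite{CHI15}. We give a direct proof that uses no facts about the Ising model.

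Our last result is an application of Theorem \ref{thm:gevrey} on the Fourier side.

\begin{theorem}\label{thm:gauss}
Let $0<\gamma<1$ and let $(X_n)_{n\in\Z}$ be a real, centered, stationary Gaussian sequence. Its covariance is $O(e^{-c|n|^\gamma})$ for some $c>0$ if and only if $(X_n)$ has the law of $\big(\sum_jq_j\xi_{n-j}\big)_{n\in\Z}$, where the $\xi_j$ are independent standard Gaussians and the $q_j$ are real numbers with $q_j=O(e^{-c'|j|^\gamma})$ for some $c'>0$.
\end{theorem}

The two classical choices of $(q_j)$ do not give this. The nonnegative square root of the spectral density may fail to be smooth, and the outer factor need not exist, since the density may vanish on an interval.

We construct the extension in Section \ref{sect:extension} and prove Theorem \ref{thm:split} in Section \ref{sect:split}. Theorems \ref{thm:gevrey}--\ref{thm:bounds} are proved in Section \ref{sect:squares}, and Theorem \ref{thm:gauss} in Appendix \ref{sect:gauss}.

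Several other ingredients have predecessors. The description of $\CM$ by almost holomorphic extensions is due to E.~M.~Dyn'kin \cite{D80}, and V.~Thilliez \cite{T20} used it to prove Joris's theorem in classes of moderate growth. R.~S.~Yulmukhametov \cite{Y99} solved the Ehrenpreis factorization problem by a balanced splitting of the zeros of an entire function. A root keeps its share of the smoothness when a function controls its own derivatives on a suitable length scale, as in \cite{RSH17,J23}. We use this mechanism for the $\db$-derivative alone, where it can be arranged by a perturbation. For sums of squares in quasianalytic classes of several variables, see \cite{P07}.

\section{Definitions and notations}
\label{sect:definitions}

The letter $C$ denotes absolute constants, which may change from one occurrence to the next. In particular, $C$ never depends on $M$ or $f$.

We write $z=x+iy$, $\partial=\frac12(\partial_x-i\partial_y)$, and $\db=\frac12(\partial_x+i\partial_y)$. Integrals over planar sets are taken with respect to area measure $dA$, and $\D$ is the unit disc. We set
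\begin{equation*}
\Omega_t:=\{z:|x|<t,\ |y|<t\}\quad\text{and}\quad\Omega_t^+:=\Omega_t\cap\HH.
\end{equation*}
A function of $y>0$ is also regarded as a function of $z\notin\R$, by evaluating it at $|y|$.

For a weight sequence $M$ we put $\lambda_k:=M_k/M_{k-1}$, so that $1\le\lambda_1\le\lambda_2\le\cdots$. It follows that $M$ is nondecreasing and $M_jM_k\le M_{j+k}$. The associated function
\begin{equation*}
h(t):=\inf_{k\ge0}M_kt^k,\qquad t>0,
\end{equation*}
is nondecreasing and at most $1$. It is positive if $\lambda_k\to\infty$.

We fix an even function $\chi\in C^\infty(\R)$ with $0\le\chi\le1$, equal to $1$ on $[-\frac14,\frac14]$ and to $0$ outside $(-\frac12,\frac12)$.

We will use two standard facts. First, $\CM(I)$ is an algebra, and $\Theta\circ f\in\CM(I)$ whenever $f\in\CM(I)$ and $\Theta$ is holomorphic near $f(I)$; see \cite{T08}. Second, if $M$ is non-quasianalytic and $I$ is a bounded open interval, there is $\kappa\in C_c^\infty(I)$ with $0\le\kappa\le1$, equal to $1$ near the midpoint of $I$, such that
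\begin{equation}\label{eq:cutoff}
|\kappa^{(k)}|\le K\,k!\,M_k\quad\text{for all }k\ge0,
\end{equation}
with $K$ depending on $I$ and $M$. Indeed, the convolution of the indicator of an interval with the normalized indicators of centered intervals of lengths $d_1,d_2,\dots$ has $k$-th derivative at most $2^k/(d_1\cdots d_k)$ \cite[Section 1.3]{H90}. One takes $d_j=2/(j\lambda_j)$ for large $j$, and makes the remaining $d_j$ small.

\section{Basic results on almost holomorphic extensions}
\label{sect:extension}

In this section, $M$ and $f$ are as in Theorem \ref{thm:bounds}, and we assume in addition that
\begin{equation}\label{eq:extra}
\lambda_k\to\infty\quad\text{and}\quad\inf f>0.
\end{equation}
None of our constants depends on these two assumptions. We start with a version of Dyn'kin's extension \cite{D80}, which we prove in order to have absolute constants.

\begin{lemma}\label{lem:dynkin}
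There is a function $F_0:\Omega_3\to\C$, smooth off the real axis, with the following properties.
\begin{enumerate}[(A)]
\item $F_0=f$ on $(-3,3)$, and $F_0(\bar z)=\overline{F_0(z)}$.
\item $|F_0|\le2$, and $F_0$ is Lipschitz with constant $CM_1$.
\item $|\db F_0|\le Ch(4y)/y$ on $\Omega_3^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\begin{equation*}
F_0(z):=\sum_{k\ge0}\chi(\lambda_{k+1}y)\,f^{(k)}(x)\frac{(iy)^k}{k!}.
\end{equation*}
The sum is locally finite for $y\ne0$, and (A) is clear. By symmetry we may take $y\ge0$. The $k$-th term vanishes unless $\lambda_{k+1}y\le\frac12$, and in that case $M_ky^k\le2^{-k}$ and $M_{k+1}y^k\le2^{-k}M_1$. Hence the series converges uniformly, $|F_0|\le2$, and $|\partial_xF_0|\le4M_1$.

For $y>0$, termwise differentiation gives
\begin{equation*}
2\db F_0=\sum_{k\ge1}\frac{(iy)^{k-1}}{(k-1)!}\Big[\big(\chi(\lambda_ky)-\chi(\lambda_{k+1}y)\big)f^{(k)}(x)+i\lambda_k\chi'(\lambda_ky)f^{(k-1)}(x)\Big].
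\end{equation*}
The $k$-th term has modulus at most $CkM_ky^{k-1}$, and it vanishes unless $\lambda_ky\le\frac12$ and $\lambda_{k+1}y\ge\frac14$. For such $k$ we have $M_ky^k\le2^{l-k}M_ly^l$ if $l\le k$, and $M_ky^k\le4^{l-k}M_ly^l$ if $l>k$. Thus $M_ky^k\le2^{-k}h(4y)$, and summing over $k$ proves (C).

Since $h(4y)\le4M_1y$, we now have $|\nabla F_0|\le CM_1$ off the real axis. As $F_0$ is continuous, (B) follows.
\end{proof}

Next we replace $h$ by a smooth function $w$ that is flat at $0$, and we introduce a length scale $r$ on which $w$ varies by a bounded factor.

\begin{lemma}\label{lem:scale}
There is a smooth nondecreasing $\sigma:(0,\infty)\to(0,1]$ such that
\begin{equation*}
w(y):=e^{1-1/\sigma(y)}\quad\text{and}\quad r(y):=y\,\sigma(y)^2
\end{equation*}
satisfy the following for all $y>0$.
\begin{enumerate}[(A)]
\item $h(4y)\le w(y)\le h(8y)$ and $0\le w'\le Cw/r$.
\item $r\le y$, $\ 0\le r'\le C$, $\ |(r^2)'|\le Cy\sigma^3$, and $|(r^2)''|\le C\sigma^2$.
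\item $w\,\sigma^{-6}\le(7l)^6M_l\,(8y)^{l-1}$ for every integer $l\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\sigma_0(y):=1/(1-\log h(4y))$ is nondecreasing with values in $(0,1]$. Fix a smooth probability density $\theta$ supported in $[0,\log2]$, and put
\begin{equation*}
\sigma(y):=\int_\R\theta(t)\,\sigma_0(e^ty)\,dt.
\end{equation*}
Then $\sigma_0(y)\le\sigma(y)\le\sigma_0(2y)$, which is the first part of (A). In the variable $\log y$, the function $\sigma$ is a mollification of a function bounded by $1$. Therefore $|y\sigma'|+|y^2\sigma''|\le C$. This gives $w'/w=\sigma'/\sigma^2\le C/r$, and (B) follows by differentiating $y\sigma^2$ and $y^2\sigma^4$.

For (C), note that $1/\sigma=1+\log(1/w)\le7l\,w^{-1/(6l)}$. Hence $w\sigma^{-6}\le(7l)^6w^{(l-1)/l}$. Now use $w\le M_l(8y)^l$ and $M_l\ge1$.
\end{proof}

The function $F_0$ may be much smaller than $\db F_0$, and its zeros may be degenerate. Subtracting a generic multiple of $w$ corrects both defects. On average, the new extension is at least as large as $w$ and has boundedly many zeros per square of side $r$.

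\begin{lemma}\label{lem:generic}
There is a function $F:\Omega_3\to\C$, smooth off the real axis, with the following properties.
\begin{enumerate}[(A)]
\item $F=f$ on $(-3,3)$, $F(\bar z)=\overline{F(z)}$, $|F|\le3$, and $F$ is Lipschitz with constant $CM_2$.
\item $|\db F|\le Cw/r$ off the real axis.
\item The set $Z:=\{a\in\Omega_2^+:F(a)=0\}$ is finite, and the real differential of $F$ is invertible at each point of $Z$.
\item With $\delta(z):=\dist(z,Z\cup\R)$, we have
\begin{equation*}
\int_{\Omega_2^+}\frac{w}{|F|}\le C\quad\text{and}\quad\int_{\Omega_2^+}\frac r\delta\le C.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in\D$, let $F:=F_0-\xi w$ on $\Omega_3^+$. Extend $F$ by $f$ to the real axis and by symmetry to the lower half of $\Omega_3$. Lemmas \ref{lem:dynkin}(C) and \ref{lem:scale}(A), together with $r\le y$, give (B). Lemma \ref{lem:scale}(C) with $l=2$ gives $w/r\le CM_2$. Thus $|w'|\le CM_2$, and since $w(0+)=0$, (A) holds as well. It remains to choose $\xi$.

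Let $G:=F_0/w$ on $\Omega_3^+$, so that $F=w(G-\xi)$ there. Put
\begin{equation*}
J:=|\partial G|^2-|\db G|^2,\qquad L:=\log(1+|G|^2),\qquad\beta:=\frac{\bar G\,\db G}{1+|G|^2}.
\end{equation*}
Here $J$ is the Jacobian of $G$. From $|G|\le2/w$ and Lemmas \ref{lem:dynkin}(C) and \ref{lem:scale}(A), we obtain
\begin{equation}\label{eq:G-bounds}
|\db G|\le\frac{C(1+|G|)}{r},\qquad|\beta|\le\frac Cr,\qquad0\le L\le\frac2\sigma.
\end{equation}
With $H:=G/(1+|G|^2)$, we have $H\db\bar G=\db L-\beta$ and $H\partial\bar G=\bar\beta$. The chain rule then gives
\begin{equation}\label{eq:jacobian}
\frac{J}{(1+|G|^2)^2}=\partial(H\db\bar G)-\db(H\partial\bar G)=\frac14\Delta L-2\re\partial\beta.
\end{equation}
For holomorphic $G$, this is the identity behind the Ahlfors--Shimizu characteristic.

Let $\phi\in C_c^\infty(\Omega_3^+)$ be nonnegative. We multiply \eqref{eq:jacobian} by $\phi$ and integrate by parts. Using $|J|\le J+2|\db G|^2$ and \eqref{eq:G-bounds}, we get
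\begin{equation}\label{eq:test}
\int\frac{\phi\,|J|}{(1+|G|^2)^2}\le C\int\brac{\frac{|\Delta\phi|}{\sigma}+\frac{|\nabla\phi|}{r}+\frac{\phi}{r^2}}.
\end{equation}
Fix a nonnegative $\psi_0\in C_c^\infty(\Omega_3)$ equal to $1$ on $\Omega_2$. For $t>0$, take
\begin{equation*}
\phi:=\psi_0\cdot\big(1-\chi(y/t)\big)\cdot r^2\quad\text{on }\Omega_3^+.
\end{equation*}
The product of the first two factors has derivatives of order $j\le2$ bounded by $Cy^{-j}$, uniformly in $t$. By Lemma \ref{lem:scale}(B), we have $\phi\le Cr^2$, $|\nabla\phi|\le Cr$, and $|\Delta\phi|\le C\sigma^2$. So the right-hand side of \eqref{eq:test} is at most $C$. Letting $t\to0$ and applying the area formula, we find
\begin{equation*}
\int_\D\ \sum_{a\in\Omega_2^+,\ G(a)=\xi}r(a)^2\,dA(\xi)=\int_{\Omega_2^+\cap\{|G|<1\}}r^2|J|\le C.
\end{equation*}
Fubini's theorem also gives
\begin{equation*}
\int_\D\int_{\Omega_2^+}\frac{dA(z)}{|G(z)-\xi|}\,dA(\xi)\le C.
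\end{equation*}
By Chebyshev's inequality and Sard's theorem, there is a regular value $\xi\in\D$ of $G$ for which
\begin{equation}\label{eq:count}
\sum_{a\in Z}r(a)^2\le C\quad\text{and}\quad\int_{\Omega_2^+}\frac w{|F|}\le C.
\end{equation}
We fix this $\xi$. Since $\inf f>0$ and $F$ is Lipschitz, $Z$ stays away from the real axis. Hence $r$ is bounded below on $Z$, and \eqref{eq:count} shows that $Z$ is finite. This proves (C) and the first half of (D).

By Lemma \ref{lem:scale}(B), there is an absolute $c\in(0,1)$ such that $|z-a|<c\,r(z)$ implies $r(z)\le2r(a)$. Where $\delta\ge cr$, we have $r/\delta\le1/c$. Where $\delta<cr$, we have $\delta<y$, so $\delta=|z-a|$ for some $a\in Z$, and $|z-a|\le r(z)\le2r(a)$. Consequently,
\begin{equation*}
\int_{\Omega_2^+}\frac r\delta\le C+\sum_{a\in Z}2r(a)\int_{|z-a|\le2r(a)}\frac{dA(z)}{|z-a|}=C+8\pi\sum_{a\in Z}r(a)^2\le C.
\end{equation*}
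This completes the proof of (D).
\end{proof}

\section{Splitting the zeros}
\label{sect:split}

This section is independent of the previous one. Let $Z=\{a_1,\dots,a_n\}\subset\HH$, and let $B_\eps$ and $\PP$ be as in \eqref{eq:weights}.

\subsection{A polynomial kernel}

Define
\begin{equation*}
q_\eps(z):=\prod_{\eps_j=1}(z-a_j)\prod_{\eps_j=-1}(z-\bar a_j)
\quad\text{and}\quad
p(z):=\prod_{j=1}^n(z-a_j)(z-\bar a_j).
\end{equation*}
Then $p>0$ on $\R$, and
\begin{equation}\label{eq:q-basic}
q_\eps q_{-\eps}=p,\qquad\overline{q_\eps(z)}=q_{-\eps}(\bar z),\qquad B_\eps=\frac{q_\eps}{q_{-\eps}}=\frac{q_\eps^2}{p}.
\end{equation}
We study the polynomial
\begin{equation*}
Q(\zeta,z):=\E\big[q_\eps(\zeta)\,q_{-\eps}(z)\big],
\end{equation*}
which has degree at most $n$ in each variable. The specific form of $\PP$ is needed only in part (B) of the next lemma.

\begin{lemma}\label{lem:kernel}
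The polynomial $Q$ has the following properties.
\begin{enumerate}[(A)]
\item Its coefficients are real, $Q(z,z)=p(z)$, and $Q(z,\bar z)=|p(z)|\,\E|B_\eps(z)|$ whenever $p(z)\neq0$.
\item For each $j$, there are $s_j\in\C$ and a polynomial $R_j$ with real coefficients such that
\begin{equation*}
Q(a_j,z)=s_j\,(z-a_j)R_j(z)\quad\text{and}\quad s_j^2=(a_j-\bar a_j)\,p'(a_j).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (A) follows from \eqref{eq:q-basic} and the symmetry $\PP(-\eps)=\PP(\eps)$.

For (B), relabel the points so that $j=n$, and write $a:=a_n$. For $\eta\in\{\pm1\}^{n-1}$, let $\tilde q_\eta$ and $\tilde p$ be the polynomials associated with $a_1,\dots,a_{n-1}$. They do not vanish at $a$. Fix $t\in\C$ with $t^2=\tilde p(a)$.

Only the signs $\eps=(\eta,-1)$ contribute to $Q(a,z)$, because $q_{(\eta,1)}(a)=0$. Separating the factors of $\PP$ that involve $a$, we have
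\begin{equation*}
\PP(\eta,-1)=c_\eta\abs{\frac{\tilde q_\eta(a)}{\tilde q_{-\eta}(a)}}^{-1/2}=c_\eta\,\frac{|t|}{|\tilde q_\eta(a)|},
\quad\text{where }c_\eta=c_{-\eta}>0.
\end{equation*}
The numbers
\begin{equation*}
e_\eta:=\frac{|t|}{t}\cdot\frac{\tilde q_\eta(a)}{|\tilde q_\eta(a)|}
\end{equation*}
have modulus one and satisfy $e_\eta e_{-\eta}=1$. Hence $\overline{e_\eta}=e_{-\eta}$. Since $\PP(\eta,-1)\tilde q_\eta(a)=t\,c_\eta e_\eta$, we get
\begin{equation*}
Q(a,z)=(a-\bar a)\,t\,(z-a)R_n(z),\quad\text{where }R_n:=\sum_\eta c_\eta e_\eta\,\tilde q_{-\eta}.
\end{equation*}
Conjugating the coefficients of $R_n$ interchanges the terms indexed by $\eta$ and $-\eta$. So $R_n$ has real coefficients. Finally, $s_n:=(a-\bar a)t$ satisfies $s_n^2=(a-\bar a)^2\tilde p(a)=(a-\bar a)p'(a)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:split}}

\begin{proof}[Proof of Theorem \ref{thm:split}]
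Fix $z=x+iy\in\HH\setminus Z$, and put $S:=Q(z,\bar z)>0$ and $\delta:=\dist(z,Z\cup\R)$. Consider the rational functions
\begin{equation*}
\Phi(\zeta):=\frac{Q(\zeta,z)\,Q(\zeta,\bar z)}{p(\zeta)(\zeta-z)(\zeta-\bar z)}
\quad\text{and}\quad
\Psi(\zeta):=\frac{Q(\zeta,\bar z)^2}{p(\zeta)(\zeta-\bar z)^2}.
\end{equation*}
Both are $O(|\zeta|^{-2})$ at infinity. By Lemma \ref{lem:kernel}(A), we have $\Phi=|\Psi|$ on $\R$. In $\HH$, the poles of $\Psi$ lie in $Z$, those of $\Phi$ lie in $Z\cup\{z\}$, and all are simple.

Put $\rho_j:=2\im a_j\,|R_j(z)|^2\ge0$. Lemma \ref{lem:kernel} gives
\begin{equation*}
\res_{a_j}\Phi=(a_j-\bar a_j)R_j(z)R_j(\bar z)=i\rho_j,\qquad
|\res_{a_j}\Psi|=\big|(a_j-\bar a_j)R_j(\bar z)^2\big|=\rho_j,
\end{equation*}
and $\res_z\Phi=S/(2iy)$. The residue theorem for $\Phi$ in $\HH$ therefore reads
\begin{equation}\label{eq:mass}
\frac1{2\pi}\int_\R|\Psi(t)|\,dt+\sum_{j=1}^n\rho_j=\frac S{2y}.
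\end{equation}
The residue theorem for $\Psi(\zeta)/(\zeta-z)$ gives
\begin{equation*}
\Psi(z)=\frac1{2\pi i}\int_\R\frac{\Psi(t)}{t-z}\,dt-\sum_{j=1}^n\frac{\res_{a_j}\Psi}{a_j-z}.
\end{equation*}
Here $|t-z|\ge\delta$ and $|a_j-z|\ge\delta$. By \eqref{eq:mass},
\begin{equation*}
\frac{S^2}{4y^2|p(z)|}=|\Psi(z)|\le\frac{S}{2y\delta}.
\end{equation*}
Thus $\E|B_\eps(z)|=S/|p(z)|\le2y/\delta$.
\end{proof}

\section{Sums of squares}
\label{sect:squares}

\subsection{Proof of Theorem \ref{thm:bounds}}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
We may assume \eqref{eq:extra}. Indeed, for $0<\eta<1$, the function $(1-\eta)f+\eta$ and the sequence $k!^{\eta}M_k$ satisfy both \eqref{eq:extra} and the hypotheses of the theorem. Once the theorem is known for them, the Arzel\`a--Ascoli theorem gives a sequence $\eta\to0$ along which the solutions converge in $C^\infty([-1,1])$. The limit satisfies $|u|^2=f$ and \eqref{eq:bounds}.

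Let $F$, $Z$, and $\delta$ be as in Lemma \ref{lem:generic}, and let $B_\eps$ and $\PP$ be associated with this $Z$.

\paragraph{Step I: a single-valued root.}
Fix $\eps$. On $\Omega_2\setminus(Z\cup\bar Z)$, the function $FB_\eps$ is locally Lipschitz and has no zeros. Around each point of $Z\cup\bar Z$, both $F$ and $B_\eps$ have winding number $\pm1$, so $FB_\eps$ has even winding number. Loops around these points generate the fundamental group of the punctured square. Hence there is a locally Lipschitz function $U_\eps$ on $\Omega_2\setminus(Z\cup\bar Z)$ with
\begin{equation*}
U_\eps^2=FB_\eps.
\end{equation*}
Since $|B_\eps|=1$ on $\R$, we have $|U_\eps|^2=f$ on $(-2,2)$. Since $B_\eps$ is holomorphic off $Z\cup\bar Z$,
\begin{equation}\label{eq:dbarU}
|\db U_\eps|=\tfrac12\,|\db F|\,|F|^{-1/2}|B_\eps|^{1/2}\quad\text{almost everywhere}.
\end{equation}

Near a point $a\in Z\cup\bar Z$, the quantity $|F|$ is comparable to $|z-a|$, and $B_\eps$ has at worst a simple pole. So $U_\eps$ is bounded there and $\db U_\eps=O(|z-a|^{-1})$. Integrating by parts outside small discs around these points, we conclude that the distributional derivative $\db U_\eps$ on $\Omega_2$ is the locally integrable function in \eqref{eq:dbarU}.

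\paragraph{Step II: the choice of signs.}
We have $|B_\eps(\bar z)|=|B_{-\eps}(z)|$ and $\PP(-\eps)=\PP(\eps)$. So the two halves of $\Omega_2$ contribute equally to the expectations below.

At a point of $\Omega_2^+$, either $\delta=y$, or $\delta$ is the distance to a zero of $F$. In both cases Lemma \ref{lem:generic}(A) gives $|F|\,y/\delta\le CM_2$. By Theorem \ref{thm:split},
\begin{equation*}
\E\int_{\Omega_2}|U_\eps|^2\le4\int_{\Omega_2^+}\frac{|F|\,y}{\delta}\le CM_2.
\end{equation*}
Theorem \ref{thm:split} also gives $\E|B_\eps|^{1/2}\le(2y/\delta)^{1/2}$. We combine this with \eqref{eq:dbarU}, Lemma \ref{lem:generic}(B), and $r=y\sigma^2$:
\begin{equation*}
\E\int_{\Omega_2}\frac{|y|\sigma^3}{\sqrt w}\,|\db U_\eps|
\le C\int_{\Omega_2^+}\frac{y\sigma^3}{\sqrt w}\cdot\frac wr\cdot\brac{\frac{y}{|F|\,\delta}}^{1/2}
=C\int_{\Omega_2^+}\brac{\frac w{|F|}}^{1/2}\brac{\frac r\delta}^{1/2}.
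\end{equation*}
The last integral is at most $C$, by the Cauchy--Schwarz inequality and Lemma \ref{lem:generic}(D). By Chebyshev's inequality, there is an $\eps$ for which $U:=U_\eps$ satisfies
\begin{equation}\label{eq:good}
\int_{\Omega_2}|U|^2\le CM_2
\quad\text{and}\quad
\int_{\Omega_2}\frac{|y|\sigma^3}{\sqrt w}\,|\db U|\le C.
\end{equation}
This choice does not depend on the order of differentiation.

\paragraph{Step III: the derivatives.}
Let $u$ be the restriction of $U$ to $[-1,1]$, so that $|u|^2=f$. Fix $\psi\in C_c^\infty(\Omega_2)$ with $0\le\psi\le1$ and $\psi=1$ on $\Omega_{3/2}$. The Cauchy--Pompeiu formula gives $\psi U=(\pi z)^{-1}*\db(\psi U)$ in the sense of distributions. Near the real axis $\db(\psi U)$ is bounded, so both sides are continuous there. Therefore
\begin{equation}\label{eq:pompeiu}
u(t)=\frac1\pi\int_{\Omega_2}\frac{\psi\,\db U+U\,\db\psi}{t-z}\,dA(z)\quad\text{for }t\in[-1,1].
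\end{equation}
In this integral $|t-z|\ge|y|$, and $|t-z|\ge\frac12$ on the support of $\db\psi$. Lemma \ref{lem:scale}(C) with $l=2k+5$ and \eqref{eq:good} give
\begin{equation*}
\int_{\Omega_2}\frac{|\db U|}{|y|^{k+1}}\le C\sup_{y>0}\frac{\sqrt w}{\sigma^3\,y^{k+2}}\le C^{k+1}\sqrt{M_{2k+5}}.
\end{equation*}
By dominated convergence, we may differentiate \eqref{eq:pompeiu} under the integral sign any number of times. We obtain
\begin{equation*}
\frac{|u^{(k)}(t)|}{k!}\le\frac1\pi\int_{\Omega_2}\frac{|\db U|}{|y|^{k+1}}+C\,2^{k}\int_{\Omega_2}|U|
\le C^{k+1}\brac{\sqrt{M_{2k+5}}+\sqrt{M_2}}.
\end{equation*}
Since $M_2\le M_{2k+5}$, this is \eqref{eq:bounds}.
\end{proof}

\subsection{Patching, and a model function}

Local solutions can be joined without increasing the number of squares.

\begin{lemma}\label{lem:patch}
Let $M,N$ be weight sequences such that $M$ is non-quasianalytic and $M_k\le A^kN_k$ for some $A$. Let $I$ be an open interval, and let $u_1,u_2\in\CN(I)$ satisfy $|u_1|=|u_2|$. Then there is $u\in\CN(I)$ with $|u|=|u_1|$ that equals $u_1$ near the left end of $I$ and $u_2$ near the right end.
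\end{lemma}

\begin{proof}
If $u_1\equiv0$, take $u=0$. Otherwise, choose $[b_1,b_2]\subset I$ with $b_1<b_2$, so short that on a neighborhood of it $u_1\ne0$ and $u_2=e^{i\vartheta}u_1$ with $\vartheta$ real and of class $\CN$. A normalized primitive of a function as in \eqref{eq:cutoff} is a real $\tau\in\CM(\R)\subset\CN(\R)$ that equals $0$ near $b_1$ and $1$ near $b_2$. Let $u$ be $u_1$ to the left of $b_1$, $e^{i\tau\vartheta}u_1$ on $[b_1,b_2]$, and $u_2$ to the right of $b_2$.
\end{proof}

The next lemma shows why the index doubles.

\begin{lemma}\label{lem:block}
Let $M$ be a weight sequence and let $k\ge1$. There is a nonnegative $\varphi_k\in C^\infty(\R)$ such that $|\varphi_k^{(j)}|\le j!\,M_j$ for all $j\ge0$, with the following property. If $\varphi_k=\sum_\nu g_\nu^2$ near $0$ for finitely many real smooth $g_\nu$, then
\begin{equation*}
\sum_\nu\brac{\frac{g_\nu^{(k)}(0)}{k!}}^2\ge e^{-2k}M_{2k}.
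\end{equation*}
\end{lemma}

\begin{proof}
The numbers $\mu_j:=j\lambda_j$ increase, and $j!\,M_j=\mu_1\cdots\mu_j$. Put
\begin{equation*}
\varphi_k(x):=(2k)!\,M_{2k}\,\mu_{2k}^{-2k}\sin^{2k}(\lambda_{2k}x).
\end{equation*}
The last factor is a sum of exponentials with frequencies of size at most $\mu_{2k}$, and the moduli of its coefficients add up to $1$. Hence $|\varphi_k^{(j)}|\le\mu_1\cdots\mu_{2k}\,\mu_{2k}^{j-2k}\le j!\,M_j$. If $\varphi_k=\sum g_\nu^2$, then $g_\nu(x)=O(|x|^k)$ for each $\nu$. So the sum in the statement equals
\begin{equation*}
\lim_{x\to0}\frac{\varphi_k(x)}{x^{2k}}=\frac{(2k)!}{(2k)^{2k}}\,M_{2k}\ge e^{-2k}M_{2k}.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Theorems \ref{thm:gevrey} and \ref{thm:class}}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Clearly (A) implies (B).

Assume (C), and let $f\in\CM(\R)$ be nonnegative. Fix $m\in\Z$. For some $A\ge1$, the function $f(m+\cdot)/A$ satisfies the hypotheses of Theorem \ref{thm:bounds} with the weight sequence $A^kM_k$. Since $M$ is derivation-closed and (C) holds, there are constants $A_1,A_2$ with
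\begin{equation*}
M_{2k+5}\le A_1^{k+1}M_{2k}\le A_2^{k+1}N_k^2\quad\text{for all }k\ge0.
\end{equation*}
Theorem \ref{thm:bounds} thus provides $u_m\in\CN((m-1,m+1))$ with $|u_m|^2=f$. By (C) and the inequality $M_k^2\le M_{2k}$, Lemma \ref{lem:patch} applies. We use it on each interval $(m,m+1)$ to pass from $u_m$ to $u_{m+1}$. The result is a function $u\in\CN(\R)$ with $f=(\re u)^2+(\im u)^2$. This proves (A).

Now suppose that (C) fails. Choose disjoint open intervals $I_m\subset(0,1)$, $m\ge1$, with midpoints $x_m$. Let $\kappa_m$ and $K_m\ge1$ be as in \eqref{eq:cutoff} for $I_m$. Since $(M_{2k}/N_k^2)^{1/k}$ is unbounded, there are integers $k_m$ with
\begin{equation*}
2^{k_m}\ge2^mK_m\quad\text{and}\quad M_{2k_m}\ge m^{k_m}N_{k_m}^2.
\end{equation*}
With $\varphi_k$ as in Lemma \ref{lem:block}, define
\begin{equation*}
f(x):=\sum_{m\ge1}2^{-k_m}\kappa_m(x)\,\varphi_{k_m}(x-x_m)\ge0.
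\end{equation*}
By the Leibniz rule and the inequality $M_lM_{j-l}\le M_j$, the $j$-th derivative of the $m$-th term is at most $2^{-m}(j+1)\,j!\,M_j$. Hence $f\in\CM(\R)$. If $f$ is a finite sum $\sum g_\nu^2$ with $g_\nu$ real and smooth, then Lemma \ref{lem:block} gives
\begin{equation*}
\sum_\nu\brac{\frac{g_\nu^{(k_m)}(x_m)}{k_m!\,N_{k_m}}}^2\ge\brac{\frac{m}{2e^2}}^{k_m}\quad\text{for all }m\ge1.
\end{equation*}
All $x_m$ lie in $[0,1]$, so some $g_\nu$ is not in $\CN(\R)$. Thus (B) fails.

Finally, take $N=M$. Moderate growth implies (C). Conversely, if $M_{2k}\le A^kM_k^2$ for all $k$, then logarithmic convexity gives $M_{j+k}^2\le M_{2j}M_{2k}\le A^{j+k}M_j^2M_k^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gevrey}]
The sequence $M_k=k!^{s-1}$ is non-quasianalytic and derivation-closed, and $M_{2k}\le4^{(s-1)k}M_k^2$. Apply Theorem \ref{thm:class} with $N=M$.
\end{proof}

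\begin{remark}\label{rem:limits}
The known obstructions to one square and to several variables (compare \cite{G63,B05,BBCP06}) persist in every non-quasianalytic class. Keep $\kappa_m$ and $x_m$ as above. Choose $c_m>0$ so small that the two series below lie in the class for all $t_m\in(0,1]$. Then choose $t_m$ so small that $t_m/\sqrt{c_m}\to0$ and $\kappa_m=1$ on $[x_m-mt_m,x_m+mt_m]$.

If $g^2=\sum_mc_m\kappa_m(x)\big((x-x_m)^2+t_m^2\big)$ with $g$ real and continuous, then $|g''(x_m)|=\sqrt{c_m}/t_m$. So $g$ is not $C^2$.

Next let $P$ be Motzkin's polynomial in two variables, which is nonnegative, has degree $6$, and is not a sum of squares of polynomials. Suppose that
\begin{equation*}
\sum_mc_m\,\kappa_m(x)\kappa_m(y)\,t_m^6\,P\brac{\frac{x-x_m}{t_m},\frac{y-x_m}{t_m}}=\sum_\nu g_\nu(x,y)^2
\end{equation*}
with finitely many real $g_\nu\in C^4(\R^2)$. The functions $c_m^{-1/2}t_m^{-3}g_\nu(x_m+t_mx,\,x_m+t_my)$ are bounded on compact sets as $m\to\infty$, and their fourth derivatives tend to $0$. Along a subsequence they converge to polynomials whose squares add up to $P$, a contradiction.
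\end{remark}

\begin{remark}\label{rem:smooth}
Theorem \ref{thm:bounds} places no restriction on the growth of $M$, so it applies locally to a constant multiple of any nonnegative smooth function. Patching as above, one finds that such a function on $\R$ is a sum of two squares of smooth functions. Thus the unpublished counterexamples attributed to P.~Cohen and D.~Epstein in the literature (see \cite{B05,BBCP06}) cannot be functions of one variable.
\end{remark}

\appendix

\section{Proof of Theorem \ref{thm:gauss}}
\label{sect:gauss}

Put $s:=1/\gamma$. We use the elementary fact that a continuous $2\pi$-periodic function lies in $G^s(\R)$ exactly when its Fourier coefficients are $O(e^{-c|n|^\gamma})$ for some $c>0$.

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
The moving average has covariance $\sum_jq_jq_{j+n}$, and
\begin{equation*}
|j|^\gamma+|j+n|^\gamma\ge\tfrac12\brac{|j|^\gamma+|n|^\gamma}.
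\end{equation*}
This proves the ``if'' part.

Conversely, let $\Gamma(n)=O(e^{-c|n|^\gamma})$ be the covariance of $(X_n)$. The function $f(x):=\sum_n\Gamma(n)e^{inx}$ is nonnegative, lies in $G^s(\R)$, and is even about both $0$ and $\pi$. By Theorem \ref{thm:gevrey}, $f=|u_0|^2$ for some $u_0\in G^s(\R)$.

Let $x_0\in\{0,\pi\}$. We claim that near $x_0$ there is a $G^s$ function $v$ with
\begin{equation*}
|v|^2=f\quad\text{and}\quad v(x_0-t)=\overline{v(x_0+t)}.
\end{equation*}

\paragraph{Case I: $f$ vanishes to infinite order at $x_0$.}
Then so does $u_0$. We take $v=u_0$ to the right of $x_0$ and extend it by the required symmetry. The extension is smooth and obeys the same derivative bounds.

\paragraph{Case II: $f$ has finite order $2m\ge0$ at $x_0$.}
Then $f(x_0+t)=t^{2m}f_1(t)$, where $f_1$ is even and $f_1(0)>0$. Taylor's formula with integral remainder shows that $f_1$ is of class $G^s$. We take $v(x_0+t):=(it)^m\sqrt{f_1(t)}$.

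\medskip
We now apply Lemma \ref{lem:patch} on a short interval to the right of $0$ and on one to the left of $\pi$. This gives a $G^s$ solution of $|u|^2=f$ on a neighborhood of $[0,\pi]$ that agrees with the symmetric solutions near the two endpoints. Extend $u$ from $[0,\pi]$ by $u(-x)=\overline{u(x)}$ and by $2\pi$-periodicity. Then $u\in G^s(\R)$ and $|u|^2=f$ on $\R$.

The Fourier coefficients $q_j$ of $u$ are real and $O(e^{-c'|j|^\gamma})$. The identity $|u|^2=f$ says that $\Gamma(n)=\sum_jq_jq_{j+n}$. Since centered Gaussian sequences with the same covariance have the same law, the proof is complete.
\end{proof}

\end{document}
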